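\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Disc}{\mathbb{D}}
\newcommand{\w}{\mathcal{W}}
\newcommand{\Cyl}{\mathcal{C}}
\newcommand{\Vol}{\operatorname{Vol}}

\title{A short proof that Weyl's energy decreases under\\ connected sums with locally conformally flat manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

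\begin{document}
\maketitle

\begin{abstract}
\noindent Let $(M,g_M)$ be a closed Bach-flat four-manifold which is neither self-dual nor anti-self-dual. Malchiodi and Malizia proved that $Z\#M$ carries a metric with less Weyl energy than $g_M$ whenever $Z$ is locally conformally flat, of positive Yamabe class and not conformal to the round sphere. We give a short proof, which also removes the last two assumptions on $Z$. Energy is gained once, on the flat model $\R^3\times\Sph^1$, and a large piece of this model is then placed in a closed manifold at an arbitrarily small cost.

\medskip
\noindent{\it Key Words:} Weyl functional, connected sums, self-duality, collapsing.

\noindent{\bf MSC 2020:} 53C18, 53C21, 58E11.
\end{abstract}

\tableofcontents

\section{Introduction}

One way to single out preferred conformal structures on a closed oriented four-manifold $M$ is to minimize the \emph{Weyl functional}
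\[
\w^M(g):=\int_M|W^g|^2\,dV_g,
\]
which depends only on the conformal class of $g$. Its critical points are the \emph{Bach-flat} metrics. Writing $W=W_++W_-$, one calls $g$ \emph{self-dual} if $W_-\equiv0$ and \emph{anti-self-dual} if $W_+\equiv0$. By the signature formula, such metrics are absolute minimizers.

Kobayashi \cite{Kob85} showed that the infimum of $\w$ is subadditive under connected sums. Strict inequalities, modelled on the one of Bauer and Kuwert \cite{BK03} for the Willmore energy, are due to Malchiodi and Malizia. In \cite{MM25} they considered two summands with nonzero Weyl curvature, and in \cite{MM26} they obtained the following result.

\begin{maintheorem}[\cite{MM26}]\label{thm:MM}
Let $(M,g_M)$ and $(Z,g_Z)$ be closed, connected, oriented four-manifolds. Suppose that $g_M$ is Bach-flat with $W_+\not\equiv0$ and $W_-\not\equiv0$, and that $(Z,g_Z)$ is locally conformally flat, of positive Yamabe class and not conformal to the round $\Sph^4$. Then $Y:=Z\#M$ has a metric $g_Y$ with $\w^Y(g_Y)<\w^M(g_M)$.
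\end{maintheorem}

The proof in \cite{MM26}, the only one we know of, starts from the classification of such manifolds $Z$ by Ricci flow \cite{CTZ12}. It constructs a singular solution of the linearized Bach equation on quotients of $\R\times\Sph^3$, using three gauge corrections, and matches it with a singular perturbation of $g_M$. The energy is then expanded on both summands. Our aim is to give a shorter argument, which yields a stronger statement.

\begin{theorem}\label{thm:main}
Let $(M,g_M)$ and $(Z,g_Z)$ be closed, connected, oriented four-manifolds. Suppose that $g_M$ is Bach-flat with $W_+\not\equiv0$ and $W_-\not\equiv0$, and that $g_Z$ is locally conformally flat. Then $Y:=Z\#M$ has a smooth metric $g_Y$ with
\[
\w^Y(g_Y)<\w^M(g_M).
\]
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(a)] Bach-flatness is used only to find a point where $W_+$ and $W_-$ are both nonzero.
\item[(b)] The case $Z=\Sph^4$ is allowed. Hence \emph{every smooth minimizer of $\w^M$ is self-dual or anti-self-dual}. In particular the product of unit spheres $\Sph^2\times\Sph^2$ is not a minimizer; see \cite{Kob85,LeB23} for this question.
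\item[(c)] As in Theorem \ref{thm:MM}, nothing is asserted about the Yamabe constant of $g_Y$. Thus (b) is compatible with Gursky's theorem \cite{Gur98}, by which the product metric on $\Sph^2\times\Sph^2$ minimizes $\w$ among metrics of positive Yamabe class.
\end{itemize}
\end{remark}

The proof has two independent steps. First we attach $M$ to the flat manifold
\[
\Cyl:=\R^3\times(\R/\Z),
\]
and find a metric on $\Cyl\#M$ which has less energy than $g_M$ and is the standard flat metric outside a compact set. Here we keep several ideas from \cite{MM25,MM26}: the inversion of $M$ at a point, the summation of the resulting pole over deck transformations, and the choice of point and frame which gives a sign to the interaction between $W_+$ and $W_-$. An interaction of this kind appeared earlier in \cite{GV16}. What makes $\Cyl$ convenient is that its deck transformations are translations, so the series converges as it stands. Moreover, Green's formula and the inversion reduce the energy balance to one elementary integral over $\Sph^3$.

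The gain is now a fixed positive number. It therefore suffices to find a large tube
\[
\Cyl_R:=\{x'\in\R^3:|x'|<R\}\times(\R/\Z)
\]
in a closed manifold whose Weyl energy is \emph{small}, rather than zero. The second step does this on $\Sph^4$. It uses Ivan\v si\'c's theorem \cite{Iva04,Iva12} that $\Sph^4$ is a Dehn filling of a hyperbolic manifold. Making Weyl energy small by collapsing goes back to \cite{Kob85}, and hyperbolic cusps have been used in related gluing problems by Anderson \cite{And06} and Taubes \cite{Tau16}. For Theorem \ref{thm:MM} alone, one may replace Ivan\v si\'c's theorem by the classification already used in \cite{MM26}; see Remark \ref{rem:CTZ}. No statement of \cite{MM25,MM26} is assumed.

Section \ref{sec:prelim} contains the linear identities we need. In Section \ref{sec:model} we construct the correction on $\Cyl$ and compute its energy, and in Section \ref{sec:tubes} we produce the flat tubes. Section \ref{sec:conclusion} deals with the sign of the interaction and completes the proof.

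\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and the linearized Weyl tensor}

Repeated indices are summed, $g_E$ is the Euclidean metric, and $B_r\subset\R^4$ is the ball of radius $r$ about $0$. We fix a smooth function $\eta\colon\R\to[0,1]$ with $\eta=0$ on $(-\infty,\frac12]$ and $\eta=1$ on $[\frac34,\infty)$. Our curvature convention is such that $g_{ij}=\delta_{ij}-\frac13R_{kijl}z_kz_l+O(|z|^3)$ in normal coordinates.

Let $\mathscr W$ be the space of trace-free algebraic curvature tensors on $\R^4$, with the product $\langle U,V\rangle=U_{kijl}V_{kijl}$. The first Bianchi identity gives
\begin{equation}\label{eq:bianchi}
V_{kijl}(U_{kijl}+U_{lijk})=\tfrac32\langle U,V\rangle,\qquad U,V\in\mathscr W.
\end{equation}
For a symmetric $2$-tensor $u$, set $Du:=\frac{d}{dt}\big|_{t=0}W^{g_E+tu}$. This is the orthogonal projection onto $\mathscr W$ of the linearized curvature $\dot R_{kijl}=\frac12(\partial_{kj}u_{il}+\partial_{il}u_{kj}-\partial_{kl}u_{ij}-\partial_{ij}u_{kl})$, so
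\begin{equation}\label{eq:D}
\langle U,Du\rangle=-2\,U_{kijl}\,\partial_{kl}u_{ij},\qquad U\in\mathscr W.
\end{equation}
We call $u$ a \emph{solution} if $D^*Du=0$, where $D^*$ is the formal adjoint; this is the linearized Bach equation. If $u$ is a solution and $v$ is any symmetric $2$-tensor, \eqref{eq:D} gives Green's formula
\begin{equation}\label{eq:green}
\langle Du,Dv\rangle=\operatorname{div}J(u,v),\qquad
J_k(u,v):=2\,\partial_l(Du)_{kijl}\,v_{ij}-2\,(Du)_{kijl}\,\partial_lv_{ij}.
\end{equation}
We denote by $\beta_r(u,v)$ the outward flux of $J(u,v)$ through $\partial B_r$. If the components of $u$ and $v$ are homogeneous of degrees $m$ and $n$, then $\beta_r(u,v)=r^{m+n}\beta_1(u,v)$.

\subsection{Inverted coordinates and boundary terms}

Let $I(x)=x/|x|^2$. Then $dI_x=|x|^{-2}P_x$, where $P_x$ is the reflection in $x^\perp$. The involution $u\mapsto u^\star:=|x|^4I^*u$ fixes $g_E$, so the conformal covariance of the Weyl tensor implies
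\begin{equation}\label{eq:inv}
D(u^\star)(x)=|x|^{-4}P_x^*\big(Du(I(x))\big),\qquad
\int_{I(\Omega)}\langle D(u^\star),D(v^\star)\rangle=\int_\Omega\langle Du,Dv\rangle.
\end{equation}
For $U\in\mathscr W$ define
\[
(H_U)_{ij}:=-\tfrac13U_{kijl}x_kx_l,\qquad K_U:=H_U^\star=|x|^{-4}H_U,
\]
where the last equality holds because $(H_U)_{ij}x_j=0$. By \eqref{eq:bianchi} and \eqref{eq:D} we have $DH_U=U$, so $H_U$ is a solution. By \eqref{eq:inv}, $K_U$ is then a solution on $\R^4\setminus\{0\}$, and
\begin{equation}\label{eq:DK}
DK_U(x)=|x|^{-4}P_x^*U,\qquad \int_{\R^4\setminus B_s}|DK_U|^2=|U|^2\Vol(B_{1/s}).
\end{equation}

\begin{lemma}\label{lem:flux}
Let $q$ be a symmetric $2$-tensor whose components are homogeneous quadratic polynomials. Then, for all $U\in\mathscr W$ and $r>0$,
\[
\beta_r(q,K_U)=-\beta_r(K_U,q)=\frac{\pi^2}{6}\langle U,Dq\rangle.
\]
\end{lemma}

\begin{proof}
By homogeneity we may take $r=1$. Recall that
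\[
\int_{\Sph^3}x_ax_b=\frac{\pi^2}{2}\delta_{ab},\qquad
\int_{\Sph^3}x_ax_bx_kx_l=\frac{\pi^2}{12}(\delta_{ab}\delta_{kl}+\delta_{ak}\delta_{bl}+\delta_{al}\delta_{bk}).
\]
Since $V:=Dq$ is constant,
\begin{align*}
\beta_1(q,K_U)&=\frac23V_{kijl}U_{aijb}\int_{\Sph^3}x_k\,(\delta_{al}x_b+\delta_{bl}x_a-4x_ax_bx_l)\\
&=\frac23\Big(\frac{\pi^2}{2}-\frac{\pi^2}{3}\Big)V_{kijl}(U_{kijl}+U_{lijk})=\frac{\pi^2}{6}\langle U,V\rangle.
\end{align*}

Now consider $\beta_1(K_U,q)$. Integrals of monomials over $\Sph^3$ are combinations of products of Kronecker symbols. Hence this flux is a universal linear combination of complete contractions of $U_{kijl}\,\partial_{ab}q_{cd}$. Since $U$ is trace-free and skew in $(k,i)$ and in $(j,l)$, each such contraction is $0$ or $\pm U_{kijl}\partial_{kl}q_{ij}$. By \eqref{eq:D}, the flux therefore depends on $q$ only through $V$, and we may take $q=H_V$.

Put $v:=\eta(|x|)H_V$. Then $v$ vanishes near $0$, while $v^\star$ vanishes near infinity and equals $K_V$ near $\Sph^3$. By \eqref{eq:green}, \eqref{eq:inv} and the first part of the proof,
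\[
\beta_1(K_U,H_V)=\int_{B_1}\langle DK_U,Dv\rangle=\int_{\R^4\setminus B_1}\langle DH_U,D(v^\star)\rangle=-\beta_1(H_U,K_V)=-\frac{\pi^2}{6}\langle U,V\rangle.\qedhere
\]
\end{proof}

\section{Construction and energy of the correction on the flat model}\label{sec:model}

We write $\Cyl=\R^4/\Z e_4$ and $x=(x',x_4)$, and regard $B_r$ as a subset of $\Cyl$ when $r<\frac12$. Let $P:=P_{e_4}=\operatorname{diag}(1,1,1,-1)$.

\begin{proposition}\label{prop:linear}
Let $U\in\mathscr W$ satisfy $\langle U,P^*U\rangle>0$. Then there are $s\in(0,\frac18)$, $R>1$ and a smooth symmetric $2$-tensor $G$ on $\Cyl\setminus\{0\}$, equal to $K_U$ in $B_{2s}\setminus\{0\}$ and to $0$ outside $\Cyl_R$, such that
\begin{equation}\label{eq:gain}
\int_{\Cyl\setminus B_s}|DG|^2<|U|^2\Vol(B_{1/s}).
\end{equation}
\end{proposition}

\begin{proof}
Write $K=K_U$ and define
\[
A(x):=\sum_{n\in\Z\setminus\{0\}}\big(K(x+ne_4)-K(ne_4)\big),\qquad F:=K+A.
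\]
Since $|\nabla^mK|\le C_m|x|^{-2-m}$, the series $\sum_{n\in\Z}K(x+ne_4)$ converges absolutely and locally uniformly on $\R^4\setminus\Z e_4$, together with all its derivatives. It differs from $F$ by a constant tensor. Thus $F$ is a solution on $\Cyl\setminus\{0\}$, and summing the same bounds gives
\begin{equation}\label{eq:decay}
|\nabla^mF|\le C_m'\,|x'|^{-m}\qquad\text{for }|x'|\ge1,\ m\ge0.
\end{equation}
The tensor $A$ is smooth and even in $B_1$, and $A(0)=0$. Hence $A=q+O(|x|^4)$ with $q$ homogeneous quadratic, and this expansion can be differentiated. By \eqref{eq:DK},
\begin{equation}\label{eq:Dq}
Dq=DA(0)=\sum_{n\ne0}n^{-4}\,P^*U=\frac{\pi^4}{45}\,P^*U.
\end{equation}

For small $r>0$ put $s:=r/4$ and
\[
G_0:=K+\eta(|x|/r)A\quad\text{in }B_r\setminus\{0\},\qquad G_0:=F\quad\text{in }\Cyl\setminus B_r.
\]
This tensor is smooth and equals $K$ in $B_{2s}\setminus\{0\}$. Green's formula \eqref{eq:green} gives
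\begin{gather*}
\int_{\Cyl\setminus B_r}|DG_0|^2=-\beta_r(K+A,K+A),\qquad
\int_{\R^4\setminus B_r}|DK|^2=-\beta_r(K,K),\\
\int_{B_r\setminus B_s}\big(|DG_0|^2-|DK|^2\big)=2\beta_r(K,A)+O(r^4).
\end{gather*}
There is no contribution from infinity in the first line. Indeed, the flux of $J(F,F)$ through $\partial\Cyl_\rho$ is $O(\rho^{-3}\rho^2)$ by \eqref{eq:decay}, and $\beta_\rho(K,K)=O(\rho^{-4})$. In the second line we used that $D(\eta(|x|/r)A)$ is bounded in $B_r$ independently of $r$.

By counting degrees, $\beta_r(A,A)=O(r^4)$, and replacing $A$ by $q$ in $\beta_r(K,A)$ or $\beta_r(A,K)$ produces an error $O(r^2)$. Lemma \ref{lem:flux} and \eqref{eq:Dq} now yield
\begin{align*}
\int_{\Cyl\setminus B_s}|DG_0|^2-\int_{\R^4\setminus B_s}|DK|^2
&=\beta_r(K,q)-\beta_r(q,K)+O(r^2)\\
&=-\frac{\pi^2}{3}\cdot\frac{\pi^4}{45}\,\langle U,P^*U\rangle+O(r^2).
\end{align*}
Fix $r$ so small that this is negative. By \eqref{eq:DK}, $G_0$ then satisfies \eqref{eq:gain}.

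Finally, let $G:=(1-\eta(|x'|/R))\,G_0$. The tensors $G$ and $G_0$ differ only where $|x'|\ge R/2$. There $DG$ and $DG_0$ are $O(|x'|^{-2})$ by \eqref{eq:decay}, uniformly for large $R$. The two energies thus differ by $O(R^{-1})$, and \eqref{eq:gain} holds when $R$ is large.
\end{proof}

\section{Flat tubes in spheres of small Weyl energy}\label{sec:tubes}

We use the following four-dimensional analogue of the hyperbolicity of the Borromean rings.

\begin{theorem}[Ivan\v si\'c \cite{Iva04,Iva12}]\label{thm:ivansic}
There is a complete hyperbolic four-manifold of finite volume, with five cusps of cross-section $\T^3$, which has the following property. Let $N$ be the compact manifold obtained by truncating its cusps. Then attaching a copy of $\Disc^2\times\T^2$ to each component of $\partial N$, by a suitable diffeomorphism, gives a manifold diffeomorphic to the standard $\Sph^4$.
\end{theorem}

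A second, explicit proof is given by Martelli \cite[Theorem 1(2) and Section 1]{Mar24}. Every diffeomorphism of $\T^3$ is isotopic to an affine one \cite{Wal68}, so we take the attaching maps to be affine.

\begin{proposition}\label{prop:tube}
For all $R,\varepsilon>0$ there is a metric $g$ on $\Sph^4$ with $\w^{\Sph^4}(g)<\varepsilon$ which contains an isometric copy of $(\Cyl_R,g_E)$.
\end{proposition}

\begin{proof}
In each cusp the hyperbolic metric has the form $t^{-2}(dt^2+k_0)$, with $k_0$ flat on $\T^3$. After a conformal change, $N$ therefore has a metric with $W\equiv0$ which equals $dt^2+k_0$ near each boundary component.

Fix a metric $g_{\Disc}$ on $\Disc^2$ which is a flat cylinder near the boundary. On each $\Disc^2\times\T^2$ take the product metric
\[
g_{\Disc}+\delta^2d\theta_1^2+\delta^4d\theta_2^2,\qquad\theta_1,\theta_2\in\R/\Z.
\]
The norm of its curvature does not depend on $\delta$, so its Weyl energy is $O(\delta^3)$. For small $\delta$, its flat part contains the product of a Euclidean $3$-ball of radius $\delta/3$ with a circle of length $\delta^2$. This set is homothetic to $\Cyl_{1/(3\delta)}$. Fix $\delta$ so small that $1/(3\delta)>R$ and that the five pieces have total energy less than $\varepsilon/2$.

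Through the affine attaching map, each piece induces a metric $k_1$ on the corresponding component $\T^3$ of $\partial N$. Both $k_0$ and $k_1$ have constant coefficients. Between $N$ and the piece, insert the neck $[0,L]\times\T^3$ with the metric
\[
dt^2+(1-\eta(t/L))\,k_0+\eta(t/L)\,k_1.
\]
This gives a smooth metric on $\Sph^4$. On a neck, the first and second derivatives of the coefficients are $O(L^{-1})$ and $O(L^{-2})$. So the curvature is $O(L^{-2})$, the volume is $O(L)$, and the energy is $O(L^{-3})$. For large $L$ the total energy is less than $\varepsilon$. Multiplying the metric by $\delta^{-4}$ completes the proof.
\end{proof}

\section{Conclusion of the proof}\label{sec:conclusion}

\subsection{Choice of the point and of the frame}

The arguments for the next lemma are those of \cite[Section 6.2]{MM26}; we give them in full.

\begin{lemma}\label{lem:sign}
Let $(M,g_M)$ be as in Theorem \ref{thm:main}. There are a point $p\in M$ and an orthonormal basis of $T_pM$ in which $U:=W^{g_M}(p)$ satisfies $\langle U,P^*U\rangle>0$.
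\end{lemma}

\begin{proof}
Near any point, $g_M$ is conformal to a scalar-flat metric $g$, because the conformal Laplacian annihilates some positive function on any sufficiently small ball. The Bach equation for $g$ has the form $\Delta\mathrm{Ric}=\mathrm{Riem}*\mathrm{Ric}$. In harmonic coordinates, $\mathrm{Ric}_{ij}=-\frac12g^{ab}\partial_{ab}g_{ij}$ up to terms of lower order, so
\[
g^{ab}g^{cd}\partial_{abcd}\,g_{ij}=f_{ij}(g,\partial g,\partial^2g,\partial^3g)
\]
with $f$ real analytic. Smooth solutions of analytic elliptic systems are analytic \cite{Mor58}, so $g$ is analytic in these coordinates. It follows that the interior of the zero set of $W_+$ is closed in $M$. Since $M$ is connected and $W_+\not\equiv0$, this interior is empty. The same holds for $W_-$. The open dense sets $\{W_+\neq0\}$ and $\{W_-\ne0\}$ thus have a common point $p$.

An oriented orthonormal basis of $T_pM$ determines the orthogonal bases
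\[
\omega_1^\pm=e^2\wedge e^3\pm e^1\wedge e^4,\qquad
\omega_2^\pm=e^3\wedge e^1\pm e^2\wedge e^4,\qquad
\omega_3^\pm=e^1\wedge e^2\pm e^3\wedge e^4
\]
of $\Lambda^2_\pm$. Regard $W_\pm(p)$ as trace-free symmetric endomorphisms of $\Lambda^2_\pm$. The map $\mathrm{SO}(4)\to\mathrm{SO}(\Lambda^2_+)\times\mathrm{SO}(\Lambda^2_-)$ is onto, so we can choose the basis in such a way that the $\omega_i^\pm$ are eigenvectors, with eigenvalues $\lambda_1^\pm\ge\lambda_2^\pm\ge\lambda_3^\pm$. We have $\sum_i\lambda_i^\pm=0$, and $\lambda_1^\pm>\lambda_3^\pm$ because $W_\pm(p)\ne0$. Since $P$ exchanges $\omega_i^+$ and $\omega_i^-$,
\[
\langle U,P^*U\rangle=8\sum_i\lambda_i^+\lambda_i^-=\frac83\sum_{i<j}(\lambda_i^+-\lambda_j^+)(\lambda_i^--\lambda_j^-)>0.\qedhere
\]
\end{proof}

\subsection{The metric on the connected sum}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $p$, the basis and $U$ from Lemma \ref{lem:sign}, and then $s$, $R$ and $G$ from Proposition \ref{prop:linear}. These data remain fixed.

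\medskip\noindent\emph{Gluing $M$ to $\Cyl$.}
Replace $g_M$ by $e^{2f}g_M$, where $f(p)=0$, $df(p)=0$ and $\nabla^2f(p)$ is the Schouten tensor at $p$. This makes $\mathrm{Ric}(p)=0$ without changing $U$ or the energy. In normal coordinates $z$ at $p$ we then have $g_M=g_E+H_U+O(|z|^3)$. For small $a>0$, substitute $z=\Phi_a(x):=a\,I(x)$. On the fixed annulus $\{s/2\le|x|\le2s\}$ we obtain
\[
a^{-2}|x|^4\,\Phi_a^*g_M=g_E+a^2K_U+E_a,\qquad \|E_a\|_{C^2}=O(a^3).
\]
On $\Cyl\setminus\overline B_{s/2}$ define
\[
g_a:=g_E+a^2G+\big(1-\eta(|x|/2s)\big)E_a,
\]
where the last term is extended by zero outside $B_{2s}$. For small $a$ this is a metric. It equals $g_E$ outside $\Cyl_R$, and $W^{g_a}=a^2DG+O(a^3)$ uniformly.

Form $X=\Cyl\#M$ by gluing $\Cyl\setminus\overline B_{s/2}$ to $M\setminus\{|z|\le a/s\}$ through $\Phi_a$, along $\{s/2<|x|<s\}$. On this overlap $g_a$ and $g_M$ are conformal, so they define a smooth conformal class on $X$. Choose a representative $g_X$ which equals $g_E$ on $\Cyl\setminus\Cyl_R$. By conformal invariance,
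\begin{align*}
\w^X(g_X)-\w^M(g_M)&=\int_{\Cyl\setminus B_s}|W^{g_a}|^2\,dV_{g_a}-\int_{\{|z|\le a/s\}}|W^{g_M}|^2\,dV_{g_M}\\
&=a^4\bigg(\int_{\Cyl\setminus B_s}|DG|^2-|U|^2\Vol(B_{1/s})\bigg)+O(a^5).
\end{align*}
By \eqref{eq:gain}, we can fix $a$ so that $\varepsilon:=\w^M(g_M)-\w^X(g_X)>0$.

\medskip\noindent\emph{Closing the end.}
Proposition \ref{prop:tube} gives a metric on $\Sph^4$ with energy less than $\varepsilon$ which contains $\Cyl_{R+1}$. Replace this tube by the corresponding part $\Cyl_{R+1}\#M$ of $(X,g_X)$. The two metrics agree on $\Cyl_{R+1}\setminus\Cyl_R$. We obtain a smooth metric $g'$ on $\Sph^4\#M\cong M$ which is flat on an open set and satisfies
\[
\w^M(g')<\w^X(g_X)+\varepsilon=\w^M(g_M).
\]

\medskip\noindent\emph{Adding $Z$.}
We use the classical conformal connected sum (cf.\ \cite[Lemma 1.2]{LeB23}). Both $(M,g')$ and $(Z,g_Z)$ have an oriented conformal chart onto the Euclidean ball $B_2$. Remove $\overline B_{1/2}$ from each, and identify the remaining annuli by the orientation-preserving conformal map $P\circ I$. This defines a conformal class on $Y=Z\#M$. Since $W^{g_Z}\equiv0$, any metric $g_Y$ in this class satisfies $\w^Y(g_Y)=\w^M(g')<\w^M(g_M)$.
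\end{proof}

We close with two variants, neither of which is needed above.

\begin{remark}\label{rem:CTZ}
Under the assumptions of Theorem \ref{thm:MM}, the tube can be found without Theorem \ref{thm:ivansic}. By \cite{Kui49}, $Z$ is not simply connected. By \cite{CTZ12}, it is then diffeomorphic to $Z_1\#\cdots\#Z_m$ with $m\ge1$, where each $Z_i$ is a compact quotient of $\R\times\Sph^3$ by a free isometric action. An orientation-preserving isometry $(t,w)\mapsto(c-t,Ow)$ has $\det O=-1$, and so has a fixed point. Hence $\partial_t$ descends to a nowhere vanishing Killing field on $Z_1$. The closure of its flow is a torus of isometries, and a nearby rational direction in this torus generates a circle action without fixed points.

Choose an invariant metric which is a flat product near one principal orbit, and scale it by $\delta^2$ along the orbits. As $\delta\to0$, the curvature stays bounded \cite{CG86} and the volume tends to $0$, while the flat region contains homothetic copies of $\Cyl_R$ with $R\to\infty$. So Proposition \ref{prop:tube} holds for $Z_1$, with either orientation of the tube, since $P$ preserves $\Cyl_R$. In the proof above, close the end with $Z_1$ and then add $Z_2,\dots,Z_m$.
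\end{remark}

\begin{remark}
The orbifold theorem of \cite{MM26} follows as well. There $M$ and $Z$ are orbifolds with isolated singularities, joined at $\Z_2$-points $p$ and $q$; the metric $g_Z$ is locally conformally flat, and $W_\pm^{g_M}(p)\neq0$. The first two steps of the proof, applied at a smooth point near $p$, lower the energy of $M$ by a fixed amount. In uniformizing normal coordinates at $p$ and at $q$, replace each metric $g$ by $g_E+\eta(|z|/r)(g-g_E)$. The curvature stays bounded as $r\to0$, so this costs $O(r^4)$. Both metrics are now flat near the singular points, and the third step applies because $P\circ I$ commutes with $-\mathrm{Id}$. No condition on the number of singular points of $Z$ is required.
\end{remark}

\begin{thebibliography}{CTZ12}
\addcontentsline{toc}{section}{References}

\bibitem[And06]{And06} M. T. Anderson, \emph{Dehn filling and Einstein metrics in higher dimensions}, J. Differential Geom. 73 (2006), 219--261.

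\bibitem[BK03]{BK03} M. Bauer and E. Kuwert, \emph{Existence of minimizing Willmore surfaces of prescribed genus}, Int. Math. Res. Not. (2003), no. 10, 553--576.

\bibitem[CG86]{CG86} J. Cheeger and M. Gromov, \emph{Collapsing Riemannian manifolds while keeping their curvature bounded. I}, J. Differential Geom. 23 (1986), 309--346.

\bibitem[CTZ12]{CTZ12} B.-L. Chen, S.-H. Tang and X.-P. Zhu, \emph{Complete classification of compact four-manifolds with positive isotropic curvature}, J. Differential Geom. 91 (2012), 41--80.

\bibitem[Gur98]{Gur98} M. J. Gursky, \emph{The Weyl functional, de Rham cohomology, and K\"ahler--Einstein metrics}, Ann. of Math. 148 (1998), 315--337.

\bibitem[GV16]{GV16} M. J. Gursky and J. A. Viaclovsky, \emph{Critical metrics on connected sums of Einstein four-manifolds}, Adv. Math. 292 (2016), 210--315.

\bibitem[Iva04]{Iva04} D. Ivan\v si\'c, \emph{Hyperbolic structure on a complement of tori in the 4-sphere}, Adv. Geom. 4 (2004), 119--139.

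\bibitem[Iva12]{Iva12} D. Ivan\v si\'c, \emph{A topological 4-sphere that is standard}, Adv. Geom. 12 (2012); see also arXiv:0810.4183.

\bibitem[Kob85]{Kob85} O. Kobayashi, \emph{On a conformally invariant functional of the space of Riemannian metrics}, J. Math. Soc. Japan 37 (1985), 373--389.

\bibitem[Kui49]{Kui49} N. H. Kuiper, \emph{On conformally-flat spaces in the large}, Ann. of Math. 50 (1949), 916--924.

\bibitem[LeB23]{LeB23} C. LeBrun, \emph{Curvature in the balance: the Weyl functional and scalar curvature of 4-manifolds}, Pure Appl. Math. Q. (2023); arXiv:2203.02528.

\bibitem[MM25]{MM25} A. Malchiodi and F. Malizia, \emph{Weyl energy and connected sums of four-manifolds}, arXiv:2505.17752.

\bibitem[MM26]{MM26} A. Malchiodi and F. Malizia, \emph{Decreasing Weyl's energy by connected sums with locally conformally flat manifolds}, arXiv:2604.17547.

\bibitem[Mar24]{Mar24} B. Martelli, \emph{Five tori in $S^4$}, arXiv:2401.03460.

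\bibitem[Mor58]{Mor58} C. B. Morrey, Jr., \emph{On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations. I}, Amer. J. Math. 80 (1958), 198--218.

\bibitem[Tau16]{Tau16} C. H. Taubes, \emph{Some 4-manifold geometry from hyperbolic knots in $S^3$}, arXiv:1602.01687.

\bibitem[Wal68]{Wal68} F. Waldhausen, \emph{On irreducible 3-manifolds which are sufficiently large}, Ann. of Math. 87 (1968), 56--88.

\end{thebibliography}

\end{document}
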